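\documentclass[oneside]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}^{+}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\title[Convexity of the $K$-Spectrum]
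{On the Convexity of the $K$-Spectrum of an Irreducible Harish-Chandra Module}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a connected real semisimple Lie group with finite center, and let $K$ be a maximal compact subgroup. We prove a convexity theorem for the $K$-types of an arbitrary irreducible $(\g,K)$-module. The convex hull of their highest weights is a polyhedron. In each coset of a fixed lattice of finite index, the highest weights are exactly the lattice points of a convex set, and the multiplicities are log-concave up to a fixed factor. For linear $G$ the polyhedron is identified, within a bounded error, with the moment image of the characteristic variety. In particular, the cones of $K$-types carried by the nilpotent $K_{\C}$-orbits of an associated variety always have a convex union. We then show that Kirillov's rule for restriction to $K$ holds, within a bounded error, on the whole unitary dual: the $K$-spectrum of each irreducible unitary representation lies at a bounded distance from the projection of finitely many coadjoint orbits having nearly the same infinitesimal character. All constants depend on $G$ alone.
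\end{abstract}

\section{Introduction}

The \emph{$K$-spectrum} of a representation $X$ of a connected real semisimple Lie group $G$ is the set $\Sigma(X)$ of highest weights of the irreducible representations of a maximal compact subgroup $K$ that occur in $X$. In \cite{Bi}, Binegar computes the analogous set for the regular functions on a family of multiplicity-free nilpotent orbit closures $\overline{\mathcal{O}_i}\subset\p$. Apart from a boundary case, it is
\begin{equation}\label{bin}
\{a_1\gamma_1+\cdots+a_i\gamma_i \mid a_j\in\Z,\ a_1\geq\cdots\geq a_i\geq 0\},
\end{equation}
where the $\gamma_j$ are strongly orthogonal noncompact weights. So it consists of the points of a lattice that lie in a convex cone. The remaining spherical nilpotent orbits are treated in \cite{BCG}, \cite{BG1}, \cite{BG2}. Such computations are meant to predict the $K$-spectra of the representations attached to the orbits (see also \cite{Ki}). In the degenerate principal series analyzed by Sahi \cite{Sa}, which are the model for \cite{Bi}, the spectra of the irreducible constituents are indeed cut out by linear inequalities.

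The general expectation behind these results is Kirillov's rule. A unitary representation should come from coadjoint orbits, and its $K$-types should fill out the projection of those orbits to the dual of the Lie algebra of $K$. By the theorems of Kirwan, Mumford, Brion and Sjamaar (\cite{Kir}, \cite{Br}, \cite{Sj}), such a projection typically meets the dominant chamber in a convex polyhedron. There are precise forms of the rule for discrete series (\cite{DHV}, \cite{Pa}) and for tempered representations (\cite{HSW}). There has also been much recent progress on the representations attached to nilpotent orbits (\cite{DM}, \cite{AIMV}).

Far less is known about the spectrum of a general irreducible module. Kazhdan--Lusztig theory computes each multiplicity, but as an alternating sum, which does not show where the answer is zero. Vogan \cite{V2} proved that the $K$-types of an infinite-dimensional module come in pencils $\mu+\N\beta$, with $\beta$ a highest weight of $\p$. The asymptotic cone of $\Sigma(X)$, introduced by Kashiwara and Vergne \cite{KaV}, is a finite union of convex cones, one for each component of the associated variety (see \cite{Ko}). But associated varieties and characteristic varieties are often reducible, and then the convexity theorems just quoted do not apply. We know of no earlier proof that even the asymptotic cone is convex.

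In this paper we show that the picture \eqref{bin} persists for all irreducible representations. Let $\Lambda$ be the weight lattice of $K$, and let $m_X(\mu)$ be the multiplicity in $X$ of the $K$-type with highest weight $\mu$. There are constants $k\in\Z_{>0}$ and $C$, depending only on $G$, for which the following hold.

\begin{enumerate}
\item For every irreducible $(\g,K)$-module $X$, the convex hull of $\Sigma(X)$ is a polyhedron, whose defining linear forms come from a fixed finite list. A weight $\mu$ belongs to $\Sigma(X)$ as soon as it lies in the convex hull of $\Sigma(X)\cap(\mu+k\Lambda)$. Moreover,
\[
m_X(\mu-\chi)\,m_X(\mu+\chi)\leq C^2\,m_X(\mu)^2\qquad(\mu\in\Lambda,\ \chi\in k\Lambda).
\]
(Theorem \ref{convex}.)

\item If $G$ is linear, $\Sigma(X)$ lies within Hausdorff distance $C$ of the moment image of the characteristic variety of $X$. This moment image is convex even when the variety is reducible, and so is the asymptotic cone of $\Sigma(X)$. (Theorem \ref{moment} and Corollary \ref{asym}.)

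\item If $G$ is linear and $X$ is unitary, there is a closed finite union $Z$ of coadjoint orbits whose projection meets the dominant chamber in a convex polyhedron within distance $C$ of $\Sigma(X)$. The orbits in $Z$ have a common infinitesimal character, within $C$ of that of $X$. (Theorem \ref{kirillov}.)
\end{enumerate}

No regularity, integrality or temperedness is assumed, and no classification of unitary representations is used. On the other hand, we do not compute the constants, and we do not determine which sets $Z$ occur.

The first statement is a non-abelian counterpart of the convexity of supports of simple weight modules (see \cite{DMP}). We reduce it to a question about a torus by means of the base affine space. This device is classical in invariant theory \cite{Gr}, and its symplectic version is implosion \cite{GJS}. The new step is to use the differential operators on that space to join any two $K$-types by a whole box of $K$-types (Lemma \ref{word}). The rounding arguments that follow are of a kind familiar from integer programming \cite{CGST}.

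The paper is arranged as follows. In \S2 we study sets of lattice points in which any two points are joined by a box. In \S3 we show that $K$-spectra are such sets and prove (1). In \S4 we identify the polyhedron, and in \S5 we pass to coadjoint orbits by a semiclassical limit.

\section{Sets of Weights Joined by Boxes}

In this section $\Lambda$ is any lattice of rank $r$, the space $\Lambda_{\R}=\Lambda\otimes\R$ has a Euclidean norm, and $W\subset\Lambda$ is a finite set. We write $\N=\{0,1,2,\ldots\}$. Call a nonempty set $\Sigma\subset\Lambda$ \emph{$W$-convex} if for all $x,y\in\Sigma$ there are $n_w\in\N$ $(w\in W)$ such that
\begin{equation}\label{box}
y=x+\sum_{w}n_ww,\qquad x+\sum_w m_ww\in\Sigma\quad\text{for all integers }0\leq m_w\leq n_w .
\end{equation}
This property is preserved by translation. No constant in this section depends on $\Sigma$.

Fix a finite set $\mathcal{F}$ of nonzero linear forms, integral on $\Lambda$, such that for each $W_0\subset W$ the cone generated by $W_0$ is an intersection of half-spaces $\{f\leq0\}$ with $f\in\mathcal{F}$. Fix also a positive integer $\delta$ divisible by the index of $\Z W_0$ in $\Lambda\cap\R W_0$ for every linearly independent $W_0\subset W$. By Carath\'eodory's theorem,
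\begin{equation}\label{delta}
\delta\Lambda\cap\cone(W_0)\subset\N W_0\qquad\text{for every }W_0\subset W .
\end{equation}

\begin{Lemma}\label{dense}
If $\Sigma$ is $W$-convex, every point of $\conv\Sigma$ lies within distance $r\sum_w|w|$ of $\Sigma$.
\end{Lemma}

\emph{Proof.} Let $x,y$ be as in \eqref{box} and $0\leq t\leq1$. Then $x+t(y-x)$ is within $\sum|w|$ of the point $x+\sum\lfloor tn_w\rfloor w$ of $\Sigma$. By induction, a convex combination of $j+1$ points of $\Sigma$ is within $j\sum|w|$ of $\Sigma$. By Carath\'eodory's theorem $j=r$ suffices. \qed

\begin{Lemma}\label{poly}
If $\Sigma$ is $W$-convex, then
\[
\conv\Sigma=\{p\in\Lambda_{\R}\mid f(p)\leq\sup\nolimits_{\Sigma}f\ \text{ for all }f\in\mathcal{F}\}.
\]
\end{Lemma}

\emph{Proof.} Let $P$ be the polyhedron on the right, which contains $\conv\Sigma$. For $x\in\Sigma$ put $W_x=\{w\in W\mid x+w\in\Sigma\}$. By \eqref{box}, $\Sigma\subset x+\cone(W_x)$. So a form $f\in\mathcal{F}$ that is nonpositive on $W_x$ has $\sup_\Sigma f=f(x)$, and it follows that
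\begin{equation}\label{tangent}
P\subset x+\cone(W_x).
\end{equation}

Let $p\in P$, and let $\Phi$ be the face of $P$ having $p$ in its relative interior. Choose a linear form $g$ whose maximum on $P$ is attained exactly on $\Phi$. Start at any point of $\Sigma$, and move from $x$ to $x+w$ whenever $w\in W_x$ and $g(w)>0$. As $W$ is finite and $g$ is bounded above, the process stops. By \eqref{tangent} it stops at a point of $\Phi$. Hence $\Sigma\cap\Phi\neq\emptyset$. For each $x\in\Sigma\cap\Phi$ we have $g\leq0$ on $W_x$, and so
\[
\Phi\subset x+\cone(W_x\cap\ker g).
\]

Suppose $p\notin\conv(\Sigma\cap\Phi)$. Then there is a linear form $h$, not constant on $\Phi$, with $h\leq h(p)$ on $\Sigma\cap\Phi$. Repeat the process with $h$, inside $\Sigma\cap\Phi$, using steps from $W_x\cap\ker g$. It stops at a point $x$ with $h\leq0$ on $W_x\cap\ker g$. Then $h\leq h(x)\leq h(p)$ on all of $\Phi$. Since $p$ is a relative interior point, $h$ is constant on $\Phi$, a contradiction. \qed

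\begin{Lemma}\label{sub}
For each subgroup $\Lambda'\subset\Lambda$ there is a finite set $W'\subset\Lambda'$ such that, for every $W$-convex $\Sigma$, the set $\Sigma\cap\Lambda'$ is empty or $W'$-convex.
\end{Lemma}

\emph{Proof.} The monoid $\{n\in\N^W\mid\sum n_ww\in\Lambda'\}$ is generated by its nonzero elements that are minimal for the componentwise order. By Dickson's lemma there are finitely many of these. Let $W'$ consist of their images $\sum n_ww$. If $x,y\in\Sigma\cap\Lambda'$, write the vector $n$ of \eqref{box} as a sum of minimal elements. Every partial sum is $\leq n$, and so gives a point of $\Sigma\cap\Lambda'$. \qed

\begin{Lemma}\label{period}
For each $v\in\delta\Lambda$ there is an integer $t(v)\geq1$ with the following property. If $\Sigma$ is $W$-convex, $x\in\Sigma$ and $x+t(v)v\in\conv\Sigma$, then $x+v\in\Sigma$.
\end{Lemma}

\emph{Proof.} Otherwise, after translating, we have $W$-convex sets $\Sigma_t$ $(t=1,2,\ldots)$ with $0\in\Sigma_t$, $tv\in\conv\Sigma_t$ and $v\notin\Sigma_t$. By Lemma \ref{dense} there are $y_t\in\Sigma_t$ with $y_t-tv$ bounded. Write $y_t=\sum n_w(t)w$ as in \eqref{box}. Passing to a subsequence, we may assume that $n_w(t)\to\infty$ for $w$ in some $W_0\subset W$, and that the other $n_w(t)$ are bounded. Then $tv$ stays at bounded distance from $\cone(W_0)$, so $v\in\cone(W_0)$. By \eqref{delta}, $v=\sum_{w\in W_0}m_ww$ with $m_w\in\N$. For large $t$ we have $m_w\leq n_w(t)$, so $v\in\Sigma_t$, a contradiction. \qed

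\begin{Proposition}\label{sat}
There is a positive integer $k$ such that, for every $W$-convex $\Sigma$ and every $z\in\Lambda$,
\[
z\in\conv\left(\Sigma\cap(z+k\Lambda)\right)\quad\Longrightarrow\quad z\in\Sigma .
\]
\end{Proposition}

\emph{Proof.} We use induction on $r$, the case $r=0$ being trivial. Let $W'$ be the set that Lemma \ref{sub} attaches to $\delta\Lambda$, and let $R$ be the distance that Lemma \ref{dense} attaches to $W'$. Put
\[
R'=R\cdot\max\{t(v)\mid v\in\delta\Lambda,\ |v|\leq R\}.
\]
For $f\in\mathcal{F}$, Lemma \ref{sub} and the inductive hypothesis attach an integer $k_f$ to the lattice $\Lambda_f=\Lambda\cap\ker f$. Let $k$ be a common multiple of $\delta$ and the $k_f$, with $k>|f|R'$ for all $f\in\mathcal{F}$.

We may assume $z=0$. Then $0\in\conv(\Sigma\cap\delta\Lambda)$, so there is an $x\in\Sigma\cap\delta\Lambda$ with $|x|\leq R$. The point $p=x-t(-x)x$ has norm at most $R'$. If $p\in\conv\Sigma$, then Lemma \ref{period} with $v=-x$ gives $0\in\Sigma$.

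If $p\notin\conv\Sigma$, Lemma \ref{poly} gives an $f\in\mathcal{F}$ with $\sup_\Sigma f<f(p)<k$. On $\Sigma\cap k\Lambda$ the values of $f$ are multiples of $k$, and hence are $\leq0$. So a convex combination of points of $\Sigma\cap k\Lambda$ that equals $0$ involves only points of $k\Lambda\cap\ker f=k\Lambda_f$. The inductive hypothesis, applied to $\Sigma\cap\Lambda_f$, now gives $0\in\Sigma$. \qed

\section{The $K$-Types of an Irreducible Module}

Let $G$ be a connected real semisimple Lie group with finite center and Lie algebra $\g_0$. Let $\theta$ be a Cartan involution, $K$ the corresponding maximal compact subgroup, and $\g=\kk+\p$ the complexified Cartan decomposition. The group $K$ is connected. Fix a maximal torus $T$ of $K_{\C}$, with weight lattice $\Lambda$, and a maximal unipotent subgroup $N$ normalized by $T$. Write $V_\mu$ for the $K$-type of highest weight $\mu$. For a $K$-module $X$ put
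\[
m_X(\mu)=\dim\Hom_K(V_\mu,X),\qquad\Sigma(X)=\{\mu\mid m_X(\mu)\neq0\},
\]
with $m_X(\mu)=0$ when $\mu$ is not dominant.

Replacing $K_{\C}$ by a finite cover only enlarges $\Lambda$, and the assertions of Theorem \ref{convex} for the larger lattice imply those for the smaller. So in this section we assume that $K_{\C}$ is the product of a torus and a simply connected semisimple group. Let $\mathcal{D}$ be the algebra of global algebraic differential operators on $K_{\C}/N$, filtered by order. The left action of $K_{\C}$ and the right action of $T$ give a decomposition $\C[K_{\C}/N]=\bigoplus_\mu V_\mu^*$, in which $V_\mu^*$ has $T$-weight $\mu$.

\begin{Theorem}[Levasseur--Stafford \cite{LS}; Ginzburg--Riche {\cite[\S3.6]{GR}}]\label{LSGR}
The $\mathcal{D}$-module $\C[K_{\C}/N]$ is simple. The algebra $\gr\mathcal{D}$ is the algebra of regular functions on $T^*(K_{\C}/N)$, and it is finitely generated.
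\end{Theorem}

These statements are proved in the references for the semisimple factor, and are elementary for the torus. Now put
\[
A=\left(U(\g)\otimes\mathcal{D}\right)^{K}.
\]
The action of $T$ on $\mathcal{D}$ defines a grading $A=\bigoplus_{\chi\in\Lambda}A_\chi$. The usual filtrations of the two factors define a compatible filtration $F_0A\subset F_1A\subset\cdots$, and we set $F_{-1}A=0$. By Theorem \ref{LSGR} and Hilbert's theorem, the commutative algebra $\gr A=(S(\g)\otimes\gr\mathcal{D})^K$ is finitely generated.

Choose $a_1,\ldots,a_s\in A$, of weights $w_1,\ldots,w_s$ and filtration degrees $d_1,\ldots,d_s$, whose symbols generate $\gr A$. Put $W=\{w_1,\ldots,w_s\}$. The \emph{degree} of a word $a_{j_1}\cdots a_{j_l}$ is $d_{j_1}+\cdots+d_{j_l}$, and its \emph{weight} is $w_{j_1}+\cdots+w_{j_l}$. We shall use two facts:
\begin{itemize}
\item[(W1)] $F_dA_\chi$ is spanned by the words of weight $\chi$ and degree $\leq d$;
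\item[(W2)] permuting the letters of a word of weight $\chi$ and degree $d$ changes it by an element of $F_{d-1}A_\chi$.
\end{itemize}

For a $(\g,K)$-module $X$, the space
\[
E=\left(X\otimes\C[K_{\C}/N]\right)^K=\bigoplus_\mu E_\mu,\qquad E_\mu=\Hom_K(V_\mu,X),
\]
is a $\Lambda$-graded $A$-module.

\begin{Lemma}\label{simple}
If $X$ is irreducible and $0\neq e\in E_\mu$, then $E_\nu=A_{\nu-\mu}\,e$ for every $\nu$.
\end{Lemma}

\emph{Proof.} As $K$ is connected, $X$ is a simple $U(\g)$-module. It has countable dimension, so its endomorphisms are scalars. By Theorem \ref{LSGR} and the density theorem, $X\otimes\C[K_{\C}/N]$ is a simple module over $U(\g)\otimes\mathcal{D}$. Given $e'\in E_\nu$, we can therefore write $e'=be$ with $b\in U(\g)\otimes\mathcal{D}$. Since $e$ and $e'$ are $K$-invariant, we may replace $b$ by its average over $K$, and then by its component of weight $\nu-\mu$. \qed

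\begin{Lemma}\label{word}
If $X$ is irreducible, then $\Sigma(X)$ is $W$-convex.
\end{Lemma}

\emph{Proof.} Let $\mu,\nu\in\Sigma(X)$ and $0\neq e\in E_\mu$. By Lemma \ref{simple} there is a least $d$ with $(F_dA_{\nu-\mu})e\neq0$. By (W1), some word $a$ of weight $\nu-\mu$ and degree $d$ satisfies $ae\neq0$. By (W2) and the minimality of $d$, every permutation of $a$ has the same effect on $e$.

Select any subset of the letters of $a$, and move these letters to the right-hand end. They form a word $a'$ with $a'e\neq0$. Hence $\mu$ plus the weight of $a'$ lies in $\Sigma(X)$. This is \eqref{box}. \qed

To compare multiplicities we need one more property of $A$. Let $\delta$ be attached to $W$ as in \S2, and put $q=2^s$.

\begin{Lemma}\label{cover}
If $\chi\in q\delta\Lambda$, there are at most $4^q$ elements $c_i\in A_\chi$ such that $A_{2\chi}=\sum_ic_iA_\chi$.
\end{Lemma}

\emph{Proof.} Consider the polyhedron $\Pi=\{t\in\R_{\geq0}^s\mid\sum t_jw_j=\chi\}$. If it is empty, then $A_{2\chi}=0$. Otherwise, let $v_1,\ldots,v_l$ be its vertices. A vertex is determined by its support, and the $w_j$ indexed by that support are linearly independent. So $l\leq q$, and each $v_i$ lies in $q\N^s$ by the choice of $\delta$. Let $J\subset\N^s\cap\Pi$ be the set of vectors
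\[
n'=\frac1q\sum_ib_iv_i,\qquad b_i\in\N,\quad\sum_ib_i=q .
\]
It has at most $\binom{2q-1}{q}\leq4^q$ elements.

Take a word of weight $2\chi$ in which $a_j$ occurs $n_j$ times. Then $n/2\in\Pi$, and the recession cone of $\Pi$ lies in $\R^s_{\geq0}$. So $n\geq\sum\alpha_iv_i$ componentwise, for some $\alpha_i\geq0$ with $\sum\alpha_i=2$. Since $\sum\lfloor q\alpha_i\rfloor\geq2q-l\geq q$, we can choose the $b_i$ with $b_i\leq q\alpha_i$. This gives an $n'\in J$ with $n'\leq n$.

By (W2), our word lies in $a_1^{n_1'}\cdots a_s^{n_s'}A_\chi$ modulo terms of lower degree. The lemma follows by induction on the degree, with the $c_i$ taken to be the words $a_1^{n_1'}\cdots a_s^{n_s'}$, $n'\in J$. \qed

\begin{Theorem}\label{convex}
There are a finite set $\mathcal{F}$ of integral linear forms on $\Lambda$, a positive integer $k$ and a constant $C$, all depending only on $G$, such that the following hold for every irreducible $(\g,K)$-module $X$.
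\begin{itemize}
\item[(i)] The set $P(X)=\conv\Sigma(X)$ is a polyhedron defined by inequalities $f\leq c_f$, with $f\in\mathcal{F}$ and $c_f\in\Z\cup\{\infty\}$. Every point of $P(X)$ is within distance $C$ of $\Sigma(X)$.
\item[(ii)] If $\mu\in\Lambda$ lies in the convex hull of $\Sigma(X)\cap(\mu+k\Lambda)$, then $\mu\in\Sigma(X)$.
\item[(iii)] If $\chi\in k\Lambda$ lies in the recession cone of $P(X)$, then $\Sigma(X)+\chi\subset\Sigma(X)$.
\item[(iv)] If $\chi\in k\Lambda$ and $\mu-\chi\in\Sigma(X)$, then $m_X(\mu+\chi)\leq C\,m_X(\mu)$. Consequently, for all $\mu\in\Lambda$ and $\chi\in k\Lambda$,
\[
m_X(\mu-\chi)\,m_X(\mu+\chi)\leq C^2\,m_X(\mu)^2 .
\]
\end{itemize}
\end{Theorem}

\emph{Proof.} The set $W$ does not depend on $X$. Let $k$ be a common multiple of $q\delta$ and the integer of Proposition \ref{sat}. By Lemma \ref{word}, part (i) follows from Lemmas \ref{dense} and \ref{poly}, part (ii) from Proposition \ref{sat}, and part (iii) from Lemma \ref{period}.

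For (iv), take $0\neq e\in E_{\mu-\chi}$. Lemmas \ref{simple} and \ref{cover} give
\[
E_{\mu+\chi}=A_{2\chi}\,e=\sum_ic_iA_\chi e=\sum_ic_iE_\mu .
\]
Hence $m_X(\mu+\chi)\leq4^q\,m_X(\mu)$. If both $\mu\pm\chi$ lie in $\Sigma(X)$, the same bound holds with $-\chi$ in place of $\chi$, and we multiply the two. Otherwise the last inequality is trivial. \qed

\subsection{Remarks}

\subsubsection{} The integer $k$ cannot be dropped. An irreducible spherical principal series of $SL(3,\R)$ contains the representations of $SO(3)$ of dimensions $1,5,7,9,\ldots$, but not the one of dimension $3$.

\subsubsection{} Part (iii) extends Vogan's pencils \cite{V2} to every asymptotic direction, at the cost of the factor $k$. Part (iv) may be compared with Okounkov's Brunn--Minkowski inequality \cite{Ok}, which is sharp but asymptotic, and concerns the functions on an irreducible variety.

\subsubsection{} We used only that a connected reductive group acts rationally, and compatibly, on a finite-dimensional Lie algebra and on a simple module over it. So the theorem also holds for the restriction of $X$ to any closed connected subgroup of $K$, whether or not the multiplicities are finite.

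\section{The Polyhedron and the Characteristic Variety}

From now on $G$ is linear. Passing to a finite cover, we assume that its complexification $G_{\C}$ is simply connected. Norms of weights are taken with respect to the Killing form. We write $d(\cdot,\cdot)$ for Hausdorff distance. The letter $C$ denotes a constant that may change from line to line.

Let $\B$ be the flag variety of $\g$, let $\h$ be the abstract Cartan subalgebra, and let $\PP\subset\h^*$ be the monoid of dominant integral weights. For $\eta\in\PP$, the sections of the line bundle $\LL(\eta)$ on $\B$ form the irreducible module $F_\eta$ of highest weight $\eta$. For a sheaf $M$ we put $M(\eta)=M\otimes\LL(\eta)$. Real and imaginary parts in $\h^*$ are taken with respect to the real span of the roots.

Let $X$ be an irreducible $(\g,K)$-module. Choose any representative $\lambda\in\h^*$ of its infinitesimal character with $\RE\lambda$ dominant. By \cite{BB}, the functor $\Gamma$ of global sections is exact on $\mathcal{D}_\lambda$-modules on $\B$, and sends simple modules to simple modules or to zero. Moreover $X=\Gamma(M)$ for a unique simple $K_{\C}$-equivariant $\mathcal{D}_\lambda$-module $M$. We write
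\[
\Ch(X)=\Ch(M)\subset T^*\B\subset\B\times\g^*
\]
for its characteristic variety. It is a union of closures of conormal bundles of $K_{\C}$-orbits, so there are only finitely many possibilities for it. For $\eta\in\PP$ put $X_\eta=\Gamma(M(\eta))$.

\begin{Lemma}\label{transl}
The module $X_\eta$ is irreducible, has infinitesimal character $\lambda+\eta$ and the same characteristic variety as $X$, and satisfies $d(\Sigma(X_\eta),\Sigma(X))\leq|\eta|$.
\end{Lemma}

\emph{Proof.} Twisting by $\LL(\eta)$ preserves simplicity and characteristic varieties. The inclusion of vector bundles $\mathcal{O}_{\B}\to F_\eta^*\otimes\LL(\eta)$ gives an injection of $(\g,K)$-modules $X\to F_\eta^*\otimes X_\eta$. So $X_\eta$ is nonzero, hence irreducible, and the adjoint map $F_\eta\otimes X\to X_\eta$ is onto. The highest weights in $F_\eta\otimes V_\mu$ differ from $\mu$ by weights of $F_\eta$, which have norm at most $|\eta|$. The same is true for $F^*_\eta$. \qed

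Let $Y\subset\B\times\g^*$ be closed, irreducible and $K_{\C}$-stable. Let $R(Y)$ be its multihomogeneous coordinate ring, that is, the image of
\[
\bigoplus_{\eta\in\PP}F_\eta\otimes S(\g)\longrightarrow\bigoplus_{\eta\in\PP}\Gamma(Y,\LL(\eta)).
\]
Then $R(Y)^N$ is a finitely generated domain \cite{Gr}. Hence
\[
S(Y)=\{(\eta,\mu)\mid V_\mu\text{ occurs in }R(Y)_\eta\}
\]
is a finitely generated monoid. It projects onto $\PP$. For real dominant $\eta$ we define the \emph{moment image}
\[
\Delta(Y,\eta)=\{\mu\in\Lambda_{\R}\mid(\eta,\mu)\in\cone S(Y)\}.
\]
Up to the usual sign convention, this is the Kirwan polyhedron of $Y$ (\cite{Br}, \cite{Sj}). It grows with $Y$, and $\Delta(Y,t\eta)=t\Delta(Y,\eta)$ for $t>0$. If $Y$ is reducible, we let $\Delta(Y,\eta)$ be the union of the moment images of its components.

\begin{Lemma}\label{slice}
For irreducible $Y$ there is a constant $C$ such that:
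\begin{itemize}
\item[(a)] $d(\Delta(Y,\eta),\Delta(Y,\eta'))\leq C|\eta-\eta'|$ for all real dominant $\eta,\eta'$;
\item[(b)] for all $\eta\in\PP$, the set $\{\mu\mid(\eta,\mu)\in S(Y)\}$ is within Hausdorff distance $C$ of $\Delta(Y,\eta)$.
\end{itemize}
\end{Lemma}

\emph{Proof.} Part (a) holds for the nonempty parallel slices of any convex polyhedron \cite{WW}. For (b), let $s_j=(\eta_j,\mu_j)$ generate $S(Y)$, and write a point of the slice as $(\eta,p)=\sum t_js_j$ with $t_j\geq0$. The weight $\eta'=\eta-\sum\lfloor t_j\rfloor\eta_j$ is integral, dominant and bounded. For each of its finitely many possible values fix an element $s'\in S(Y)$ above it. Then $s'+\sum\lfloor t_j\rfloor s_j$ is an element of $S(Y)$ above $\eta$, at bounded distance from $(\eta,p)$. \qed

\begin{Lemma}\label{family}
For each $M$ as above there are $\eta_0\in\PP$ and a constant $C$ such that
\[
d\left(\Sigma\left(\Gamma(M(\eta_0+\eta))\right),\ \Delta(\Ch(M),\eta)\right)\leq C\qquad\text{for all }\eta\in\PP .
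\]
\end{Lemma}

\emph{Proof.} Choose a $K_{\C}$-stable good filtration of $M$. The coherent sheaf $\gr M$ on $\B\times\g^*$ has a finite equivariant filtration whose quotients $\mathcal{G}_i$ are nonzero torsion-free sheaves on closed irreducible $K_{\C}$-stable subvarieties $Y_i$. The union of the $Y_i$ is $\Ch(M)$.

Resolve each $\mathcal{G}_i$, to length greater than $\dim\B$, by finite sums of line bundles pulled back from $\B$. Dominant line bundles have no higher cohomology, and the products $F_\eta\otimes F_{\eta'}\to F_{\eta+\eta'}$ are onto. It follows that for sufficiently dominant $\eta_0$:
\begin{itemize}
\item the sheaves $\mathcal{G}_i(\eta_0+\eta)$, $\eta\in\PP$, are generated by their sections and have no higher cohomology;
\item $H_i=\bigoplus_{\eta\in\PP}\Gamma(\mathcal{G}_i(\eta_0+\eta))$ is a finitely generated $R(Y_i)$-module.
\end{itemize}
By the vanishing, $\Gamma(M(\eta_0+\eta))\cong\bigoplus_i(H_i)_\eta$ as $K$-modules.

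The $R(Y_i)^N$-module $H_i^N$ is torsion-free, and it is finitely generated \cite{Gr}. So the set of $(\eta,\mu)$ such that $V_\mu$ occurs in $(H_i)_\eta$ is a finite union of translates $(\eta_a,\mu_a)+S(Y_i)$. Its slice at each $\eta\in\PP$ is nonempty. By Lemma \ref{slice}, every nonempty slice at $\eta$ of one of the translates is at bounded distance from $\Delta(Y_i,\eta)$. Finally, $\bigcup_i\Delta(Y_i,\eta)=\Delta(\Ch(M),\eta)$. \qed

The next lemma will make the constant independent of $M$.

\begin{Lemma}\label{finite}
Let $\lambda$ range over the weights with $1\leq\RE\langle\lambda,\alpha^\vee\rangle<2$ for all simple roots $\alpha$, and let $M$ range over the simple equivariant $\mathcal{D}_\lambda$-modules. Then only finitely many functions
\[
(\eta,\mu)\longmapsto m_{\Gamma(M(\eta))}(\mu),\qquad(\eta,\mu)\in\PP\times\Lambda,
\]
occur.
\end{Lemma}

\emph{Proof.} We use the following facts about standard modules (\cite{HMSW}, \cite{V1}). A standard module $I(Q,\tau,\lambda)$ is attached to a $K_{\C}$-orbit $Q\subset\B$ and an equivariant line bundle $\tau$ on $Q$ compatible with $\lambda$. It has a unique simple submodule, and every simple module arises once in this way. The matrix of composition multiplicities is unitriangular. The $K$-multiplicities of $\Gamma(I(Q,\tau,\lambda)(\eta))$ depend only on $Q$, $\tau$ and $\eta$. For $\lambda$ as in the lemma, the lowest $K$-types of $\Gamma(I(Q,\tau,\lambda))$ occur in its simple submodule.

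Compatibility prescribes the differential of $\tau$ on the compact part of a Cartan subgroup, where $\lambda$ coincides with $\RE\lambda$. As $\RE\lambda$ is bounded, the pairs $(Q,\tau)$ that occur belong to one finite set. So each of the irreducible modules $\Gamma(M)$ contains a $K$-type from one finite list, and the lengths of the standard modules are bounded. There are therefore only finitely many matrices of composition multiplicities, and finitely many inverse matrices. Express $M$ in terms of standard modules, and apply the exact functor $\Gamma(\,\cdot\,(\eta))$. \qed

\begin{Theorem}\label{moment}
There is a constant $C$, depending only on $G$, such that
\[
d\left(\Sigma(X),\ \Delta(\Ch(X),\RE\lambda)\right)\leq C
\]
for every irreducible $(\g,K)$-module $X$ of infinitesimal character $\lambda$, with $\RE\lambda$ dominant.
\end{Theorem}

\emph{Proof.} Write $X=\Gamma(M)$ and $Y=\Ch(X)$. Define $\eta\in\PP$ by $\langle\eta,\alpha^\vee\rangle=\lfloor\RE\langle\lambda,\alpha^\vee\rangle\rfloor$ for all simple $\alpha$. Let $\rho$ be half the sum of the positive roots. Then $M_0=M(\rho-\eta)$ is one of the modules of Lemma \ref{finite}.

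The conclusion of Lemma \ref{family} for $M_0$ involves only $Y$ and the function of Lemma \ref{finite}. So $\eta_0$ and $C$ can be taken from a finite list. Since $\Gamma(M_0(\eta_0+\eta))=X_{\rho+\eta_0}$, we get
\[
d\left(\Sigma(X_{\rho+\eta_0}),\Delta(Y,\eta)\right)\leq C .
\]
Now apply Lemma \ref{transl} to the first set and Lemma \ref{slice}(a) to the second. \qed

In particular, for $\xi\in\PP$, the theorem applied to $X_{n\xi}$ and Lemma \ref{slice}(a) give
\begin{equation}\label{limit}
d\left(\tfrac1n\Sigma(X_{n\xi}),\ \Delta(\Ch(X),\xi)\right)\longrightarrow0\qquad(n\to\infty).
\end{equation}

\begin{Corollary}\label{asym}
Let $X$ be an irreducible $(\g,K)$-module.
\begin{itemize}
\item[(i)] For every real dominant $\eta$, the set $\Delta(\Ch(X),\eta)$ is a convex polyhedron.
\item[(ii)] Let $\overline{\mathcal{O}_1},\ldots,\overline{\mathcal{O}_l}$ be the components of the associated variety of $X$. Then $\bigcup_j\cone\Sigma(\C[\overline{\mathcal{O}_j}])$ is convex. It is the recession cone of $P(X)$, and also the asymptotic cone of $\Sigma(X)$.
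\end{itemize}
\end{Corollary}

\emph{Proof.} Put $Y=\Ch(X)$. For $\xi\in\PP$, Theorem \ref{convex}(i) and \eqref{limit} show that the closed set $\Delta(Y,\xi)$ is a Hausdorff limit of the convex sets $\frac1nP(X_{n\xi})$. So it is convex. The case of general $\eta$ follows by homogeneity and Lemma \ref{slice}(a). A convex finite union of polyhedra is a polyhedron, which proves (i).

The image of $Y$ in $\g^*$ is the associated variety of $X_\rho$ \cite{BoB}. This is also the associated variety of $X$, by the maps in the proof of Lemma \ref{transl}. So the union in (ii) is $\Delta(Y,0)$. It is a closed convex cone at finite Hausdorff distance from both $\Sigma(X)$ and $P(X)$, and (ii) follows. \qed

\subsection{Remarks}

\subsubsection{} Suppose the associated variety of $X$ is one of the orbit closures whose functions are described by \eqref{bin}. Then the recession cone of $P(X)$ is generated by the weights $\gamma_1+\cdots+\gamma_j$, $j\leq i$. By Theorem \ref{convex}(iii), adding $k(\gamma_1+\cdots+\gamma_j)$ to the highest weight of any $K$-type of $X$ gives another one.

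\subsubsection{} Corollary \ref{asym}(i) concerns geometry alone. It is a necessary condition for a union of conormal varieties to be the characteristic variety of a simple equivariant $\mathcal{D}$-module on $\B$.

\section{Unitary Representations and Coadjoint Orbits}

We take coadjoint orbits in $i\g_0^*$, and regard $S(\g)$ as the algebra of polynomial functions on that space. Let $\pr\colon i\g_0^*\to i\kk_0^*$ be the restriction map, and view the dominant chamber $\Lambda_{\R}^+$ as a subset of $i\kk_0^*$. For a $G$-stable set $Z$ put
\[
\Delta(Z)=\pr(Z)\cap\Lambda_{\R}^+ .
\]
We say that $\zeta\in i\g_0^*$ has \emph{infinitesimal character} $\lambda\in\h^*$ if $f(\zeta)=f(\lambda)$ for all $f\in S(\g)^{G}$. The elements with a given infinitesimal character form finitely many $G$-orbits.

A direct appeal to microlocal analysis cannot be expected to give a bounded error, since a vector can be localized near $\zeta$ only to within about $|\zeta|^{1/2}$. Instead we place a given unitary representation in a family and take an exact limit. Theorem \ref{moment} then carries the result back to the original representation. The limit states in the next lemma are modeled on those of Nelson and Venkatesh \cite{NV}.

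\begin{Lemma}\label{semi}
Let $\pi_1,\pi_2,\ldots$ be unitary representations of $G$ of finite length, with infinitesimal characters $\lambda_n$. Suppose that $\lambda_n/n\to\lambda'$, and that $\frac1n\Sigma(\pi_n)$ converges in Hausdorff distance to a closed set $\Delta$. Then there is a closed $G$-stable set $Z\subset i\g_0^*$, all of whose elements have infinitesimal character $\lambda'$, such that $\Delta(Z)=\Delta$.
\end{Lemma}

\emph{Proof.} For $f\in S(\g)$ with homogeneous components $f_j$, put
\[
f^{[n]}=\sum_jn^{-j}\,\pi_n(\operatorname{sym}f_j),
\]
where $\operatorname{sym}\colon S(\g)\to U(\g)$ is symmetrization. On smooth vectors, the adjoint of $f^{[n]}$ is $\bar f^{[n]}$. Also
\begin{equation}\label{star}
f^{[n]}g^{[n]}=(fg)^{[n]}+\sum_{j\geq1}n^{-j}h_j^{[n]},
\end{equation}
where the sum is finite and the $h_j\in S(\g)$ do not depend on $n$.

Call a linear form $\varphi$ on $S(\g)$ a \emph{limit state} if there are smooth unit vectors $v_n$ of $\pi_n$, for $n$ in an infinite set, such that $\langle f^{[n]}v_n,v_n\rangle\to\varphi(f)$ for all $f$. By \eqref{star}, $\varphi(|f|^2)=\lim\|f^{[n]}v_n\|^2\geq0$. The set of limit states is stable under the following operations:
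\begin{itemize}
\item the action of $G$ (replace $v_n$ by $\pi_n(g)v_n$);
\item $\varphi\mapsto\varphi(|f|^2\,\cdot\,)$, when $\varphi(|f|^2)=1$ (normalize $f^{[n]}v_n$ and use \eqref{star});
\item pointwise limits of sequences (a diagonal argument, as $S(\g)$ has countable dimension).
\end{itemize}

Let $Z$ be the set of $\zeta\in i\g_0^*$ such that evaluation at $\zeta$ is a limit state. It is closed and $G$-stable. If $f$ is $G$-invariant, then $f^{[n]}$ is a scalar, and by Harish-Chandra's isomorphism this scalar tends to $f(\lambda')$. So every $\zeta\in Z$ has infinitesimal character $\lambda'$.

Let $q_1,\ldots,q_l$ be homogeneous generators of $S(\kk)^K$, including the quadratic form given by the Killing form. On a $K$-type $V_{\mu_n}$ the operator $q_j^{[n]}$ is a scalar. If $\mu\in\Lambda_{\R}^+$, these scalars tend to $q_j(\mu)$ for all $j$ if and only if $\mu_n/n\to\mu$.

Suppose $\zeta\in Z$ and $\pr(\zeta)=\mu\in\Lambda_{\R}^+$, and let $v_n$ be the corresponding vectors. Then
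\[
\sum_j\left\|\left(q_j^{[n]}-q_j(\mu)\right)v_n\right\|^2\longrightarrow0 .
\]
Decomposing $v_n$ under $K$, we find $\mu_n\in\Sigma(\pi_n)$ with $\mu_n/n\to\mu$. Hence $\Delta(Z)\subset\Delta$.

Conversely, let $\mu\in\Delta$. Choose $\mu_n\in\Sigma(\pi_n)$ with $\mu_n/n\to\mu$, and unit vectors $v_n$ of $K$-type $\mu_n$. Let $\{x_j\}$ be the union of orthonormal bases of $\kk_0$ and $\p_0$. Then $-\sum x_j^2=2\Omega_K-\Omega_G$, where $\Omega_K$ and $\Omega_G$ are the Casimir elements. So if $v$ involves only $K$-types with highest weights of norm at most $t$,
\[
\sum_j\|\pi_n(x_j)v\|^2\leq C\left(t^2+|\lambda_n|^2+1\right)\|v\|^2 .
\]
Each $x_j$ moves highest weights by a bounded amount. It follows that there is a constant $B$ such that, for every $m$,
\[
\limsup_n\ n^{-m}\|\pi_n(x_{j_1}\cdots x_{j_m})v_n\|\leq B^m .
\]

A subsequence of the $v_n$ therefore defines a limit state $\varphi$ with $\varphi(|x_j|^{2m})\leq B^{2m}$ for all $j$ and $m$. A positive linear form with these bounds is integration against a compactly supported probability measure $\omega$ on $i\g_0^*$. Since $\varphi(|q_j-q_j(\mu)|^2)=0$ for all $j$, the support of $\omega$ projects into $K\cdot\mu$.

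Let $\zeta$ be a point of the support. By the Stone--Weierstrass theorem, the point mass at $\zeta$ is a weak limit of probability measures $|f|^2\omega$ with $f\in S(\g)$. So $\zeta\in Z$. As $Z$ is $K$-stable, $\mu\in\Delta(Z)$. \qed

To construct the family we use the following known results.

\begin{Theorem}[\cite{BW}, \cite{SV}, \cite{V3}, \cite{KV}, \cite{Kn}]\label{known}
Let $X$ be an irreducible $(\g,K)$-module. Let $\h$ be the $\theta$-stable Cartan subalgebra of its Langlands parameter, and $\lambda\in\h^*$ the corresponding representative of its infinitesimal character.
\begin{itemize}
\item[(a)] If $X$ is unitary, then $|\RE\lambda-\theta\RE\lambda|$ is bounded by a constant depending only on $G$.
\end{itemize}
Let $\mathfrak{q}=\mathfrak{l}+\mathfrak{u}\supset\h$ be a $\theta$-stable parabolic subalgebra, $L=N_G(\mathfrak{q})$, and $\mathcal{R}$ the functor of cohomological induction in degree $\dim(\mathfrak{u}\cap\kk)$. Call $\lambda_1\in\h^*$ \emph{good} if $\RE\langle\lambda_1,\beta^\vee\rangle>0$ for all roots $\beta$ of $\mathfrak{u}$.
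\begin{itemize}
\item[(b)] If $\lambda$ is good, then $X=\mathcal{R}\sigma$ for an irreducible $(\mathfrak{l},L\cap K)$-module $\sigma$ of infinitesimal character $\lambda-\rho(\mathfrak{u})$. If $X$ is unitary, so is $\sigma$.
\item[(c)] Let $\sigma_1$ have finite length and infinitesimal character $\lambda_1-\rho(\mathfrak{u})$, with $\lambda_1$ good. Then $\mathcal{R}\sigma_1$ has finite length and infinitesimal character $\lambda_1$, and its $K$-multiplicities are determined by the $(L\cap K)$-multiplicities of $\sigma_1$. It is irreducible, or unitary, whenever $\sigma_1$ is. In the good range $\mathcal{R}$ commutes with the translation functors.
\item[(d)] Every irreducible unitary representation of $L$ is unitarily induced from a representation $\sigma_0\otimes e^{i\nu}$ of a real parabolic subgroup of $L$. Here $\sigma_0$ is irreducible unitary with real infinitesimal character, and $\nu$ is real.
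\end{itemize}
\end{Theorem}

Part (a) is the bound on the continuous parameter that comes from the boundedness of matrix coefficients \cite[IV.5.2]{BW}. Parts (b) and (c) are found in \cite{SV}, \cite[Theorems 1.2 and 1.3]{V3} and \cite{KV}. Part (d) is \cite[Theorem 16.10]{Kn}. The next lemma is a coarse form of the familiar reduction of unitary representations to small parameters (compare \cite{SRV}).

\begin{Lemma}\label{deform}
Let $X$ be irreducible and unitary. There are a representative $\lambda$ of its infinitesimal character with $\RE\lambda$ dominant, a weight $\xi\in\PP$, and unitary representations $\pi_1,\pi_2,\ldots$ of finite length, such that:
\begin{itemize}
\item[(i)] $|\xi-\RE\lambda|$ is bounded by a constant depending only on $G$;
\item[(ii)] $\pi_n$ has infinitesimal character $\lambda+n(\xi+i\IM\lambda)$;
\item[(iii)] $\Sigma(\pi_n)=\Sigma(X_{n\xi})$.
\end{itemize}
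\end{Lemma}

\emph{Proof.} Take $\h$ and $\lambda$ as in Theorem \ref{known}, and choose positive roots making $\RE\lambda$ dominant. Put $t_\alpha=\langle\RE\lambda,\alpha^\vee\rangle$ for simple $\alpha$. Let $h$ be the largest height of a coroot. By (a) there is a constant $b$, depending only on $G$, that bounds $|\langle\RE\lambda-\theta\RE\lambda,\beta^\vee\rangle|$ for all roots $\beta$. Define $c_0=0$ and $c_{j+1}=hc_j+b+1$. For some $j\leq\operatorname{rank}\g$, the interval $(c_j,c_{j+1}]$ contains no $t_\alpha$.

Let $\mathfrak{q}=\mathfrak{l}+\mathfrak{u}$ be the standard parabolic subalgebra whose Levi factor has the simple roots $\alpha$ with $t_\alpha\leq c_j$. Then $\langle\RE\lambda,\beta^\vee\rangle>c_{j+1}$ for the roots $\beta$ of $\mathfrak{u}$, while $\langle\RE\lambda,\beta^\vee\rangle\leq hc_j$ for all other roots. If $\beta$ is a root of $\mathfrak{u}$, then
\[
\langle\RE\lambda,(\theta\beta)^\vee\rangle>c_{j+1}-b>hc_j ,
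\]
so $\theta\beta$ is also a root of $\mathfrak{u}$. Thus $\mathfrak{q}$ is $\theta$-stable and $\lambda$ is good. By (b), $X=\mathcal{R}\sigma$ with $\sigma$ irreducible and unitary.

Let $\xi_1=\sum_{t_\alpha>c_j}t_\alpha\varpi_\alpha$, where the $\varpi_\alpha$ are the fundamental weights. It is dominant, orthogonal to the roots of $\mathfrak{l}$, and at bounded distance from $\RE\lambda$. The same holds for $\theta\xi_1$, because $\theta$ preserves $\mathfrak{l}$ and $\mathfrak{u}$ and moves $\RE\lambda$ by a bounded amount. So $\frac12(\xi_1+\theta\xi_1)$ lies in the cone of $\theta$-fixed dominant weights orthogonal to the roots of $\mathfrak{l}$. This is one of finitely many rational polyhedral cones, so it contains an integral weight $\xi$ satisfying (i). Being $\theta$-fixed, $\xi$ defines a unitary character $\C_\xi$ of $L$.

Write $\sigma=\operatorname{Ind}(\sigma_0\otimes e^{i\nu})$ as in (d), and put
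\[
\sigma_n=\operatorname{Ind}\left(\sigma_0\otimes e^{i(n+1)\nu}\right)\otimes\C_{n\xi},\qquad\pi_n=\mathcal{R}\sigma_n .
\]
The representation $\sigma_n$ is unitary, with infinitesimal character $\lambda+n(\xi+i\IM\lambda)-\rho(\mathfrak{u})$. By (c), $\pi_n$ is unitary and satisfies (ii).

The restriction of an induced representation to $L\cap K$ does not depend on $\nu$. So $\pi_n$ has the same $K$-multiplicities as the irreducible module $\mathcal{R}(\sigma\otimes\C_{n\xi})$. Translation from $\lambda+n\xi$ to $\lambda$ carries both this module and $X_{n\xi}$ to $X$. An irreducible module is determined by such a translate when the translate is nonzero. Hence the two modules are isomorphic, and (iii) follows. \qed

\begin{Theorem}\label{kirillov}
Let $G$ be a connected linear semisimple Lie group. There is a constant $C$, depending only on $G$, with the following property. For every irreducible unitary representation $X$ of $G$, with infinitesimal character $\lambda$, there is a closed set $Z\subset i\g_0^*$, consisting of finitely many coadjoint orbits, such that:
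\begin{itemize}
\item[(i)] the elements of $Z$ have a common infinitesimal character $\lambda'$ with $|\lambda'-\lambda|\leq C$, and their elliptic parts are all conjugate;
\item[(ii)] $\Delta(Z)$ is a convex polyhedron;
\item[(iii)] $d(\Sigma(X),\Delta(Z))\leq C$.
\end{itemize}
\end{Theorem}

\emph{Proof.} Take $\lambda$, $\xi$ and $\pi_n$ from Lemma \ref{deform}, and put $Y=\Ch(X)$ and $\lambda'=\xi+i\IM\lambda$. Then $|\lambda'-\lambda|\leq C$. By \eqref{limit}, the sets $\frac1n\Sigma(\pi_n)$ converge to $\Delta(Y,\xi)$. Lemma \ref{semi} gives a closed $G$-stable set $Z$, of infinitesimal character $\lambda'$, with
\[
\Delta(Z)=\Delta(Y,\xi).
\]
This set is convex by Corollary \ref{asym}. By Lemma \ref{slice}(a) it is at bounded distance from $\Delta(Y,\RE\lambda)$, and hence from $\Sigma(X)$ by Theorem \ref{moment}.

It remains to compare elliptic parts. Let $\zeta=\zeta_{\kk}+\zeta_{\p}$ be the Cartan decomposition of an element of $Z$. The quantity $|\zeta_{\kk}|^2-|\zeta_{\p}|^2$ is constant on $Z$. So on the closure of an orbit, $|\zeta_{\kk}|$ is smallest exactly at the vectors of minimal norm. By \cite{RS}, these lie in the orbit of the semisimple part and satisfy $[\zeta_{\kk},\zeta_{\p}]=0$. For such a vector, $\zeta_{\kk}$ is the elliptic part, and it has norm $|\RE\lambda'|=|\xi|$.

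Thus $|\xi|$ is the least norm of a point of $\Delta(Z)$, and the elliptic part of every element of $Z$ is conjugate to a point of $\Delta(Z)$ of that norm. A convex set has only one point of least norm. \qed

\subsection{Remarks}

\subsubsection{} Unitarity is essential in Theorem \ref{kirillov}. If $G$ is simple and noncompact, a finite-dimensional representation has a bounded spectrum, while every nonzero coadjoint orbit has an unbounded projection. So the conclusion fails for all finite-dimensional representations of large highest weight.

\subsubsection{} For real $\lambda$, part (i) says that $Z=G\cdot(\zeta_e+\mathcal{N})$, where $\zeta_e$ is elliptic and $\mathcal{N}$ is a union of nilpotent orbits of its centralizer. This is the shape predicted by the orbit method. The theorem goes from representations to orbits only. It does not address the converse problem, raised in \cite{Bi} for the orbits $\mathcal{O}_i$, of constructing a unitary representation from a given orbit.

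\end{document}
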